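\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\eps{\varepsilon}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\E{\mathbb{E}}
\newcommand\Prob{\mathbb{P}}
\newcommand\mb{\mathsf{b}}
\newcommand\ms{\mathsf{s}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cJ{\mathcal{J}}
\newcommand\scp[2]{\langle #1,#2\rangle}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\Ent}{Ent}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem*{theopr}{Theorem 2$'$}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\title{The order of the dimension free $L^p$-bounds for products of
Euclidean balls and for unconditional bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
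\maketitle

\begin{abstract}
Sommer proved that the centered Hardy--Littlewood maximal operator of a
product of Euclidean balls has $L^p$-bounds, $p>1$, which depend neither
on the number of the balls nor on their dimensions. We show that its norm
is comparable to $p/(p-1)$, with absolute constants. The same holds for a
large class of bodies without product structure, which contains all
$\ell^q$-balls and the unit balls of all unconditional norms on
$\mathbb C^m$. For an arbitrary unconditional convex body in $\R^n$, we
determine the norm up to a logarithm of $p/(p-1)$. Both upper bounds follow
from a dimension free entropy inequality.
\end{abstract}
\tableofcontents

\section{Introduction}

Let $B\subset\R^n$ be a convex body which is symmetric about the origin.
Its centered Hardy--Littlewood maximal operator is given by
\[
  M_Bf(x):=\sup_{t>0}\frac1{|B|}\int_B|f(x+ty)|\dd y .
\]
For the Euclidean ball, Stein \cite{ste} bounded $\|M_B\|_{p\to p}$
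independently of $n$ for every $p>1$. Bourgain \cite{bou1,bou2} and Carbery
\cite{car} did so for all $B$ when $p>3/2$. The range $p>1$ was reached by
M\"uller \cite{mue} for $\ell^q$-balls with fixed $q<\infty$, by Bourgain
\cite{bou3} for the cube, and by Sommer \cite{som} for products of
Euclidean balls of arbitrary dimensions. Very recently, Mirek, Szarek and
Wr\'obel \cite{msw} found a short proof for the cube. Together with
Niksi\'nski \cite{mnsw}, they then treated all \emph{unconditional} bodies,
that is, those invariant under sign changes of the coordinates. Finally,
Wang \cite{wan} obtained dimension free bounds for all $p>1$ and all convex
bodies with barycenter at the origin.

This leaves the question of how large the bound is. Write $p':=p/(p-1)$. In
a fixed dimension the norm has the order $p'$, and Stein and Str\"omberg
\cite{ss} gave the estimate $Cnp'$. Wang's dimension free constant is
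$\exp(Cp')$, and we know of no smaller one in the literature that covers
the bodies of \cite{som}. Our first result is Sommer's theorem with a
constant of the optimal order.

\begin{theo}\label{theo:one}
Let $B=B_1\times\dots\times B_\ell$ be a product of centered Euclidean
balls of any dimensions. Then
\begin{equation}\label{eq:one}
  \frac1{12}\,\frac p{p-1}\le\|M_B\|_{p\to p}\le C\,\frac p{p-1},
  \qquad 1<p<\infty,
\end{equation}
where $C$ is an absolute constant.
\end{theo}

The lower bound is easy, and it holds for every symmetric convex body. Two
obvious routes to the upper bound are closed. Treating the factors one
after another costs a power of $p'$ for each of them. Interpolation from a
weak type $(1,1)$ estimate is not available either, since Aldaz \cite{ald}
showed that the weak type constants of the cubes are unbounded.

Our proof does not need a product structure. Suppose that the coordinates
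are divided into blocks, $y=(y^{(1)},\dots,y^{(m)})$ with
$y^{(j)}\in\R^{d_j}$, and that each $\R^{d_j}$ carries an unconditional norm
$\|\cdot\|_{(j)}$. We call this a \emph{block structure} of $B$ if
$\chi_B(y)$ depends only on the numbers $\|y^{(j)}\|_{(j)}$. Every
unconditional body has a block structure with all $d_j=1$. Below, $f^*$
denotes the decreasing rearrangement of $|f|$.

\begin{theo}\label{theo:two}
Let $B$ be an unconditional convex body and $1<p<\infty$. The following
estimates hold with an absolute constant $C$.
\begin{enumerate}
\item[(i)] If $B$ has a block structure with all $d_j\in\{2,3\}$, then
$\|M_B\|_{p\to p}\le Cp'$. Moreover,
\begin{equation}\label{eq:llogl}
  \int_0^u(M_Bf)^*(v)\dd v\le C\int_0^uf^*(v)\log\frac uv\dd v,\qquad u>0.
\end{equation}
\item[(ii)] In general, $\|M_B\|_{p\to p}\le Cp'\log(e+p')$.
\end{enumerate}
\end{theo}

Part (i) applies to the $\ell^q$-balls, uniformly in $1\le q\le\infty$, and
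to the unit ball of any unconditional sum of spaces $\ell^{q_k}_{n_k}$ with
$n_k\ge2$. It also applies to every convex body in $\mathbb C^m$ that is
invariant under rotations of the single coordinates. Inequality
\eqref{eq:llogl} is a dimension free $L\log L$ estimate. One would like to
have the bound $Cp'$ for every symmetric convex body, and we do not prove
this. We do not know whether the logarithm in (ii) is needed, and our
method says nothing about bodies without coordinate symmetries.

We now describe the argument. As in \cite{bou3}, we smooth the average over
$tB$ by a Gaussian of width $s$. We estimate the derivatives of the
resulting function in $L^1$, in terms of the entropy that $f$ loses under
the heat flow. The derivative in $s$ is small by a bound on Fisher
information. This bound is an elementary counterpart, for unconditional
bodies, of the integration by parts estimate underlying \cite{wan}.

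The derivative in $t$ is a sum over the blocks of differences between a
boundary average and a solid average. Such differences, or the coordinate
chords behind them, are used in \cite{kla,mnsw,msw}. Only the negative part
of this derivative matters to us. In Section \ref{sec:block} we show that a
block contributes little more than a martingale term, unless the function
is highly concentrated in that block. In Section \ref{sec:blocks} we count
the exceptional blocks. Each of them uses up a fixed amount of entropy, and
a logarithmically larger amount if $d_j\ge2$. This is the only difference
between (i) and (ii). Section \ref{sec:scales} adds up the scales.

Throughout, $C$ and $c$ are positive absolute constants that may change
from line to line, and $x_+=\max\{x,0\}$. We write $\gamma_s$ for the
centered Gaussian density with covariance $s^2\,\mathrm{Id}$.

\section{Reduction to an entropy inequality}

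From now on, $B$ is an unconditional convex body with a block structure. We
treat two cases at once. In case (i) all $d_j$ are $2$ or $3$, and in case
(ii) all $d_j$ are $1$. Let $Y$ be uniformly distributed in $B$, and put
\[
  A_tf(x):=\E f(x+tY),\qquad R_j:=\|Y^{(j)}\|_{(j)} .
\]
Theorem \ref{theo:two} is invariant under linear maps. After a diagonal
map, the coordinate vectors have norm $1$ in each block, and $\E R_j^2=1$.
The unit ball $D_j$ of the $j$-th norm then satisfies
\begin{equation}\label{eq:round}
  [-\tfrac13,\tfrac13]^{d_j}\subset D_j\subset[-1,1]^{d_j}.
\end{equation}
Given the other blocks, $Y^{(j)}$ is uniform in $\lambda_jD_j$, where
$\lambda_j\ge R_j$ is a function of $(R_k)_{k\ne j}$. The coordinates $Y_i$
are uncorrelated, so we obtain
\begin{equation}\label{eq:cov}
  \E Y_i^2\ge c,\qquad \E\scp Y\xi^2\le|\xi|^2 .
\end{equation}

We work on a torus $\T=(\R/a\mathbb Z)^n$ of any size, with Lebesgue
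measure. Let $f$ be a function on $\T$ that lies between two positive
constants, with mean value $\bar f$. Put $f_s:=f*\gamma_s$ and
\[
  \Ent f:=\int f\log\frac f{\bar f},\qquad
  I(f):=\int\frac{|\nabla f|^2}f,\qquad
  \cH f:=\sup_{r>0}\frac1r\int_0^rf_{\sqrt v}\dd v .
\]
By convexity, convolution with a probability measure increases neither
$\Ent f$ nor any of the integrals $\int(\partial_if)^2/f$. De Bruijn's
identity $\partial_s\Ent f_s=-sI(f_s)$ therefore gives
\begin{equation}\label{eq:bruijn}
  \int_0^\infty s^2I(f_s)\frac{\dd s}s\le\Ent f,\qquad
  s^2I(f_s)\le3(\Ent f_{s/2}-\Ent f_s).
\end{equation}
The rest of the paper is devoted to the following statement.

\begin{theopr}
For $B$ and $f$ as above, there is a function $W\ge0$ with
\[
  M_Bf\le C\cH f+W,\qquad \int W\le C\Lambda\Ent f .
\]
Here $\Lambda=1$ in case (i), and $\Lambda=\log(e+\log(\sup f/\inf f))$ in
case (ii).
\end{theopr}

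We record some elementary facts. Let $\beta(a,b):=a\log(a/b)-a+b$. For a
positive random variable $U$, the mean $\E\beta(U,b)$ is smallest at
$b=\E U$. Also, for $0<a'\le a$,
\begin{equation}\label{eq:beta}
  (\sqrt a-\sqrt b)^2\le\beta(a,b),\qquad
  \beta(a',b)\le2\beta(a,b)+2(a-a').
\end{equation}
The second inequality follows from convexity in $a'$ and from
$\beta(0,b)=b\le2\beta(a,b)+2a$. Finally, for $x\in\R$ and $K>0$,
\begin{equation}\label{eq:elem}
  (x-1)_+\le e^{-x}-1+x,\qquad
  (x-K)_+\le\frac{x_+^2}K\le\frac2K(e^x-1-x).
\end{equation}

\begin{proof}[Proof of Theorem \ref{theo:two}, given Theorem 2$'$]
For $0<\theta\le1$ put $w(\theta):=1$ in case (i) and
$w(\theta):=\log(e+\log(1/\theta))$ in case (ii). Let $E,S\subset\R^n$ be
bounded measurable sets with $\alpha:=|E|/|S|\in(0,1]$. Place both in one
period of a large torus, and take $f=\alpha+\chi_E$. Then
\[
  \Ent f=\int\beta(f,\bar f)\le\int\beta(f,\alpha)\le2|E|\log(2/\alpha).
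\]
The Hopf--Dunford--Schwartz theorem \cite[Section VIII.7]{ds}, applied to
the heat semigroup as in \cite{ss}, states that
$|\{\cH g>v\}|\le C\|g\|_1/v$. Hence
$\int_S\cH f\le C|E|\log(e/\alpha)$, and Theorem 2$'$ yields
\begin{equation}\label{eq:sets}
  \int_SM_B\chi_E\le C|E|\,w(\alpha)\log(e/\alpha).
\end{equation}
Define $Tg(u):=\int_0^1g(\theta u)w(\theta)\dd\theta$. We have
$T\chi_E^*(u)\ge1$ for $u<|E|$, and $T\chi_E^*(u)\ge w(|E|/u)|E|/u$ for
$u\ge|E|$. So \eqref{eq:sets} implies
\begin{equation}\label{eq:major}
  \int_SM_Bf\le C\int_0^{|S|}Tf^*(u)\dd u
\end{equation}
for $f=\chi_E$. If $|S|<|E|$, this is trivial. Writing
$|f|=\int_0^\infty\chi_{\{|f|>v\}}\dd v$ and using monotone convergence, we
get \eqref{eq:major} for all $f$ and $S$. In case (i), this is
\eqref{eq:llogl}. The function $Tf^*$ is decreasing, so the
Hardy--Littlewood--P\'olya majorization principle and Minkowski's
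inequality give
\[
  \|M_Bf\|_p\le C\|Tf^*\|_p\le C\|f\|_p\int_0^\infty e^{-x/p'}w(e^{-x})\dd x .
\]
The integral equals $p'$ in case (i). In case (ii) it is at most
$p'\log(e+p')$, by Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:one}]
Let $B':=B\times[-1,1]^2$. Testing on $f\otimes\chi_{[-L,L]^2}$ with
$L\to\infty$ shows that $\|M_B\|_{p\to p}\le\|M_{B'}\|_{p\to p}$. Divide
the coordinates of each ball of dimension at least $2$ into pairs and
triples, with the Euclidean norm. The remaining factors of $B'$ form a box
of dimension at least $2$, which we divide likewise, with weighted maximum
norms. Thus Theorem \ref{theo:two}(i) applies to $B'$.

For the lower bound, let $B$ be any symmetric convex body, and let $\rho$
be the density of the first coordinate of a uniform point in $B$. It is
even and log-concave, and we may scale it so that $\rho(0)=1$. Then
$\rho(1/4)\ge1/2$, since otherwise $\rho(x)\le2^{-4x}$ for $x\ge1/4$ and
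$\int_0^\infty\rho<1/2$. Consequently, the maximal function of
$\chi_{[0,1]}$ formed with the dilates of $\rho$ is at least
$\frac18\min\{1,1/x\}$ for $x>0$. Testing $M_B$ on the indicator of
$[0,1]\times[-L,L]^{n-1}$ with $L\to\infty$, we find
$\|M_B\|_{p\to p}\ge\frac18(p')^{1/p}\ge\frac18e^{-1/e}p'\ge p'/12$.
\end{proof}

\section{Reflections in a single block}\label{sec:block}

In this section $d\le3$, and $\|\cdot\|$ is an unconditional norm on $\R^d$
whose unit ball $D$ satisfies \eqref{eq:round}. Let $y$ be uniform in $D$.
Denote the laws of $y$ and $y/\|y\|$ by $\mb$ and $\ms$, and their dilates
by $\mb_r$ and $\ms_r$. Consider the chord of $D$ through $y$ that is
parallel to $e_i$, and let $\ms^{(i)}$ be the law of its endpoint nearest
to $y$. Integrating by parts, first along rays and then along these chords,
we see that
\begin{equation}\label{eq:parts}
  \E\scp y{\nabla g(y)}=d\int g\dd(\ms-\mb),\qquad
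  \ms=\frac1d\sum_{i=1}^d\ms^{(i)} .
\end{equation}
Let $y'$ arise from $y$ by independent random sign changes, and put
\[
  V_g(z):=\E\big(g(z+y)-g(z+y')\big)^2 .
\]
Our aim is the following inequality.

\begin{prop}\label{prop:block}
Let $h>0$ and $0\le\phi\le1$ be continuous functions on a torus
$(\R/a\mathbb Z)^d$, and let $0<\delta\le1/8$. Put $\eta:=\delta^{1/4}$ if
$d\ge2$, $\eta:=3/4$ if $d=1$, and
\[
  \pi(z,r):=\ms\{\theta:h*\ms_r(z+r\theta)\le\eta h(z)\} .
\]
Then, with $\cJ:=\int V_{\sqrt h}$ and $\cE:=\int hV_\phi$,
\[
  \int h\cdot(\mb-\ms)*\phi
  \le24\,\E\int h(z)\,\pi(z,\|y\|)\,\phi(z+y)\dd z
  +C\delta^{1/4}\cJ+C\delta^{-8}\cE .
\]
\end{prop}

We need three lemmas. The first says that a function with many approximate
centers of symmetry is almost constant.

\begin{lemma}\label{lem:line}
Let $d=1$ and $D=[-1,1]$, and let $\phi\colon\R\to[0,1]$ be continuous. If
$V_\phi\le\tau^2$ on a compact set $S$ of diameter at most $1/4$, then
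\[
  \int_S|(\mb-\ms)*\phi|\le C\tau^{1/2}.
\]
\end{lemma}

\begin{proof}
We may assume $|S|>0$. Put $z_-:=\min S$, $z_+:=\max S$,
$J:=[z_--1,z_++1]$ and $u:=2(z_+-z_-)$, so that $2|S|\le u\le1/2$. The
reflection in $z_-$, followed by that in $z_+$, is the translation by $u$.
If $x,x+u\in J$, then $|x-z_-|\le1$ and $|(2z_--x)-z_+|\le1$. Hence
\[
  \|\phi(\cdot+u)-\phi\|_{L^2(J\cap(J-u))}\le C\tau .
\]
Let $\tilde\phi(x)=\sum_kc_ke^{2\pi ikx/u}$ be the $u$-periodic function
that agrees with $\phi$ on the first period in $J$. As $J$ meets at most
$C/u$ periods, telescoping gives $\|\phi-\tilde\phi\|_{L^2(J)}\le C\tau/u$.
For $z\in S$, the function $\tilde\phi-\tilde\phi(2z-\cdot)$ thus has norm
at most $C\tau/u$ in $L^2[z-1,z+1]$, and so
\begin{equation}\label{eq:four}
  \sum_k|c_k-c_{-k}e^{-4\pi ikz/u}|^2\le C\tau^2/u^2 .
\end{equation}
For $k\ne0$, the function $e^{-4\pi ikz/u}$ runs uniformly through the
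circle as $z$ runs through $[z_-,z_+]$. Therefore
$\int_S|\zeta-e^{-4\pi ikz/u}|^2\dd z\ge c|S|^3/u^2$ whenever $|\zeta|=1$.
Since $|c_k|=|c_{-k}|$, integration of \eqref{eq:four} over $S$ yields
$\sum_{k\ne0}|c_k|^2\le C\tau^2/|S|^2$. It follows that
$\|\phi-c_0\|_{L^2(J)}\le C\tau/|S|$. The integral in the lemma is thus at
most $C\tau/|S|$. It is also at most $|S|$, which proves the claim.
\end{proof}

\begin{lemma}\label{lem:poinc}
Let $P\subset\R^d$ be a cube of side $6$, and let $G\subset P$ satisfy
$|P\setminus G|\le2^{-8}$. Then every continuous $g$ satisfies
\[
  \min_{b\in\R}\int_P(g-b)^2\le C\int_GV_g .
\]
\end{lemma}

\begin{proof}
We have $y'=-y$ with probability $2^{-d}$. By \eqref{eq:round},
$C\int_GV_g$ therefore dominates the integral of $(g(x)-g(x'))^2$ over all
pairs with midpoint in $G$ and $|x-x'|_\infty\le1/2$. Let $P'\subset P$ be
a cube of side $1/2$ and $x,x'\in P'$. The points $x''\in P'$ for which
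$(x+x'')/2$ or $(x'+x'')/2$ lies outside $G$ have measure at most
$2^{d+1}2^{-8}\le|P'|/2$. Averaging the triangle inequality over the other
points $x''$, we get
$\iint_{P'\times P'}(g(x)-g(x'))^2\le C\int_GV_g$. It remains to cover $P$
by a fixed chain of overlapping cubes $P'$.
\end{proof}

\begin{lemma}\label{lem:trans}
If $d\ge2$, there are measures $0\le\ms',\ms''\le\ms$ of mass at least
$1/12$ such that their dilates satisfy
\[
  \int_{\R^d}(g*\ms'_r)(g*\ms''_r)\le Cr^{-d}\|g\|_1^2,\qquad g\ge0,\ r>0.
\]
\end{lemma}

\begin{proof}
Let $\ms'$ be the restriction of $\ms^{(2)}/d$ to $\{y_1,y_2>0\}$, and
$\ms''$ that of $\ms^{(1)}/d$ to $\{y_1>0>y_2\}$. Both have mass $1/(4d)$.
It suffices to show that the image of $\ms'\otimes\ms''$ under subtraction
has a density bounded by $C$. Let $d=3$; for $d=2$ one omits $w$ and $w'$
below. The two measures are images of bounded densities on subsets of
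$[0,1]\times[-1,1]$ under maps
\[
  (u,w)\mapsto(u,a(u,w),w),\qquad (v,w')\mapsto(b(v,w'),-v,w'),
\]
where $a$ and $b$ are concave, and nonincreasing in the first variable. For
fixed $w,w'$, this monotonicity makes $(u,v)\mapsto(u-b,a+v)$ injective,
with Jacobian $1+\partial_ua\,\partial_vb\ge1$. The third coordinate of the
difference is $w-w'$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:block}]
After passing to a large multiple of the period, we can cut the torus into
equal cubes $Q$ with side between $1/8$ and $1/4$. Let $Q^*$ be the
concentric cube of side $6$, let $a_Q$ be the mean of $\sqrt h$ on $Q^*$,
and put
\begin{gather*}
  \omega_Q:=\int_{Q^*}(\sqrt h-a_Q)^2,\qquad
  m_Q:=\int_{Q^*}h=6^da_Q^2+\omega_Q,\\
  o_Q^2:=\min_b\int_{Q^*}(\phi-b)^2,\qquad \cE_Q:=\int_{Q^*}hV_\phi .
\end{gather*}
Then $\sum\cE_Q\le C\cE$, and $\sum\omega_Q\le C\cJ$ by Lemma
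\ref{lem:poinc}. Call $Q$ \emph{flat} if $\omega_Q\le2^{-10}a_Q^2$, and
\emph{rough} otherwise. For flat $Q$, Lemma \ref{lem:poinc} applies to
$G=Q^*\cap\{\sqrt h\ge a_Q/2\}$. Thus
\begin{equation}\label{eq:flat}
  a_Q^2o_Q^2\le C\cE_Q,\quad m_Q\le Ca_Q^2\quad(Q\text{ flat}),\qquad
  m_Q\le C\omega_Q\quad(Q\text{ rough}).
\end{equation}
Define
\[
  \psi:=(\mb-\ms)*\phi,\qquad
  \tilde h:=\sum_{Q\text{ flat}}a_Q^2\chi_Q,\qquad
  E:=\bigcup_Q\{z\in Q:h(z)>m_Q/\delta\}.
\]
We split $\int h\psi$ into $\int\tilde h\psi$ and the integrals of
$(h-\tilde h)\psi$ over the flat cubes outside $E$, the rough cubes outside
$E$, and $E$.

\emph{The step function.} The measure $\mb-\ms$ is even and has mass zero.
Symmetrization therefore gives
\[
  \Big|\int\tilde h\psi\Big|\le\iint\big(\tilde h(z)-\tilde h(z+v)\big)_+
  |\phi(z+v)-\phi(z)|\dd z\dd(\mb+\ms)(v).
\]
Only points $z$ in flat cubes $Q$ contribute. If $z+v\in Q'$, then
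$Q\subset Q^*\cap Q'^*$, so
$|a_Q-a_{Q'}|\le C(\omega_Q+\omega_{Q'})^{1/2}$. If $Q'$ is rough, we also
have $a_{Q'}^2\le C\omega_{Q'}$. In either case,
$(\tilde h(z)-\tilde h(z+v))_+\le Ca_Q(\omega_Q+\omega_{Q'})^{1/2}$. As
$\int_Q|\phi(\cdot+v)-\phi|\le2o_Q$, the Cauchy--Schwarz inequality and
\eqref{eq:flat} yield $|\int\tilde h\psi|\le C(\cJ\cE)^{1/2}$.

\emph{Flat cubes.} On $Q\setminus E$ we have
$|h-a_Q^2|\le C\delta^{-1/2}a_Q|\sqrt h-a_Q|$, and
$\|\psi\|_{L^2(Q)}\le2o_Q$. Together with the step function, these cubes
contribute at most $C(\cJ\cE/\delta)^{1/2}\le C\delta\cJ+C\delta^{-2}\cE$.

\emph{Rough cubes.} Fix $i$ and a chord of $D$ parallel to $e_i$. Let
$\psi_0(z)$ be the mean of $\phi(z+\cdot)$ over the chord, minus its mean
over the two endpoints. Let $V_0(z)$ be the mean square, over the chord, of
the difference between $\phi(z+\cdot)$ and its reflection in the midpoint.
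If the chord has length $2L$, we cover each segment of $Q$ parallel to
$e_i$ by at most $2/L$ intervals of length $L/4$. The rescaled Lemma
\ref{lem:line} then shows that
$\int_{Q\cap\{V_0\le\delta^8\}}|\psi_0|\le C\delta^2$. Since $|\psi_0|\le1$,
we get
\[
  \int_{Q\setminus E}h|\psi_0|\le C\delta m_Q+\delta^{-8}\int_QhV_0 .
\]
Now take the chord through $y$, and average over $y$ and $i$. By
\eqref{eq:parts} the mean of $\psi_0$ is $\psi$, and the mean of $V_0$ is
at most $2^dV_\phi$. By \eqref{eq:flat}, the rough cubes contribute at most
$C\delta\cJ+C\delta^{-8}\cE$.

\emph{The set $E$.} Here $0\le h-\tilde h\le h$ and $\psi\le\mb*\phi$, so
the contribution is at most $\E\int_Eh(z)\phi(z+y)\dd z$. Put $r:=\|y\|$
and $E_r:=\{z\in E:\pi(z,r)<1/24\}$. Since
$\chi_E\le24\pi(\cdot,r)+\chi_{E_r}$, it remains to prove
\begin{equation}\label{eq:bad}
  \E\int_{E_r\cap Q}h\le C\delta^{1/4}\omega_Q .
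\end{equation}
Let $g:=(\sqrt h-a_Q)^2\chi_{Q^*}$, so that $\|g\|_1=\omega_Q\le m_Q$. On
$Q^*$ we have $h\le2a_Q^2+2g$, and $h\le4g$ wherever $h\ge4a_Q^2$. In
particular,
\begin{equation}\label{eq:small}
  \int_{E\cap Q}h\le4\omega_Q,\qquad |E\cap Q|\le4\delta .
\end{equation}

If $d=1$ and $z\in E_r\cap Q$, then $\pi(z,r)=0$, which forces
$h(z+2r)>h(z)/2\ge4a_Q^2$. Hence $h(z)\le8g(z+2r)$. As $r$ is uniform in
$[0,1]$, the left side of \eqref{eq:bad} is at most
$4|E\cap Q|\omega_Q\le16\delta\omega_Q$.

If $d\ge2$ and $z\in E_r\cap Q$, then
$2a_Q^2\le2\delta h(z)\le\eta h(z)/2$. Therefore
$g*\ms_r(z-r\theta)\ge\eta h(z)/4$ for all $\theta$ outside a set of
$\ms$-measure less than $1/24$. It follows that
\[
  \eta^2h(z)^2\le C\,(g*\ms_r*\ms_r')(z)\,(g*\ms_r*\ms''_r)(z).
\]
By Lemma \ref{lem:trans},
\[
  \int_{E_r\cap Q}h\le\frac\delta{m_Q}\int_{E_r\cap Q}h^2
  \le C\delta^{1/2}r^{-d}\omega_Q .
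\]
The geometric mean of this bound and the first one in \eqref{eq:small} is
$C\delta^{1/4}r^{-d/2}\omega_Q$. Since $\E r^{-d/2}=2$, this proves
\eqref{eq:bad}.
\end{proof}

\section{Summation over the blocks}\label{sec:blocks}

We return to $B$ and $\T$. Given $R:=(R_1,\dots,R_m)$, the blocks $Y^{(j)}$
are independent, and $Y^{(j)}$ has the law $\sigma_j:=\ms_{R_j}$, formed
with the $j$-th norm. We regard $\sigma_j$ as a measure on $\R^n$, so that
$\sigma:=\sigma_1*\dots*\sigma_m$ is the conditional law of $Y$. For a
positive Lipschitz function $h$ on $\T$, put
\[
  \dot Ah:=\partial_tA_th\big|_{t=1},\qquad
  \iota_h:=\log h(Z)-\log(h*\sigma)(Z+Y).
\]
The symbol $\E_h$ means that $Z$ is integrated against $h\dd x$,
independently of $Y$. We do not require $\int h=1$ in this notation.

\begin{prop}\label{prop:sum}
There is an absolute constant $C_0$ such that, for all such $h$ and all
$K\ge2^{24}$,
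\[
  \int\big({-\dot Ah}-C_0K\,A_1h\big)_+
  \le\frac C\kappa\,\E_h(\iota_h-K)_++CK^{-1/32}\,\E_h\iota_h .
\]
Here $\kappa=\log K$ in case (i), and $\kappa=1$ in case (ii).
\end{prop}

\begin{proof}
By homogeneity we may assume $\int h=1$, and we drop the index $h$. Let
$0\le\phi\le1$ be continuous, and put
\[
  h_j:=h*\sigma_1*\dots*\sigma_{j-1},\qquad
  \phi_j:=\phi*\sigma_{j+1}*\dots*\sigma_m .
\]
Neither function depends on $R_j$. Conditioning on $(R_k)_{k\ne j}$ and
using \eqref{eq:parts} in the $j$-th block, we obtain
\begin{equation}\label{eq:der}
  -\int\phi\,\dot Ah=\sum_{j=1}^md_j\,\E\int h_j\cdot
  (\mb_{\lambda_j}-\ms_{\lambda_j})*\phi_j .
\end{equation}
Let $X_1:=Z$, $X_{j+1}:=X_j+Y^{(j)}$ and $X:=X_{m+1}$, and let $\cF_j$ be
generated by $R,X_1,\dots,X_j$. Given $R$, the point $X_j$ has density
$h_j$. Moreover, $\phi_{j-1}(X_j)=\E[\phi(X)\mid\cF_j]$ and
$\E\phi(X)=\int\phi\,A_1h$. Take $\delta:=K^{-1/8}$ and $\eta$ as in
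Proposition \ref{prop:block}, and define
\[
  \rho_j:=\frac{h_{j+1}(X_{j+1})}{h_j(X_j)},\qquad
  N:=\#\{j:\rho_j\le\eta\},\qquad
  \Pi:=\sum_j\Prob(\rho_j\le\eta\mid\cF_j).
\]
Note that $\iota=-\sum_j\log\rho_j$.

We apply Proposition \ref{prop:block}, dilated by $\lambda_j$, to the
$j$-th term of \eqref{eq:der}, keeping the variables of the other blocks
fixed. This gives
\begin{equation}\label{eq:three}
  -\int\phi\,\dot Ah\le72\,\E[\Pi\phi(X)]+CK^{-1/32}\sum_j\cJ_j+CK\sum_j\cE_j,
\end{equation}
where $\cJ_j$ and $\cE_j$ are the quantities $\cJ$ and $\cE$, integrated
over the remaining variables and radii. Sign changes preserve $\sigma_j$.
By the triangle inequality and \eqref{eq:beta}, we therefore have
\begin{align*}
  \cE_j&\le4\,\E\big(\phi_j(X_{j+1})-\phi_{j-1}(X_j)\big)^2,\\
  \cJ_j&\le4\,\E\int\beta\big(h_j(x-Y^{(j)}),h_{j+1}(x)\big)\dd x
  =-4\,\E\log\rho_j .
\end{align*}
Hence $\sum\cJ_j\le4\E\iota$. Martingale differences are orthogonal, so
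$\sum\cE_j\le4\E\phi(X)^2\le4\E\phi(X)$.

To estimate $\Pi$, we reverse time. Given $R,X_{j+1},\dots,X_{m+1}$, the
block $Y^{(j)}$ has the density $h_j(X_{j+1}-\cdot)/h_{j+1}(X_{j+1})$ with
respect to $\sigma_j$. So $\rho_j$ has conditional mean $1$, and
\[
  S:=\sum_j\log\frac{1+\rho_j}2
  =-\frac\iota2+\sum_j\log\cosh\frac{\log\rho_j}2
\]
satisfies $\E e^S=1$. We have $\eta=K^{-1/32}$ in case (i) and $\eta=3/4$
in case (ii). Thus
\begin{equation}\label{eq:count}
  c\kappa N\le S+\iota/2 .
\end{equation}
Since $\E S\le0$, it follows that $\E N\le C\E\iota$. Also,
$\E(e^S-1-S)=-\E S\le\E\iota/2$. Next, $\Pi-N$ is a sum of martingale
differences for $(\cF_j)$, whence $\E(\Pi-N)^2\le\E N$. By \eqref{eq:elem},
\[
  \E(S-K)_++\E(\Pi-N-K)_+\le C\E\iota/K .
\]
On the other hand, \eqref{eq:count} shows that
\[
  \Pi\le CK+(\Pi-N-K)_++C(S-K)_++\frac C\kappa(\iota-K)_+ .
\]
Inserting all this into \eqref{eq:three}, we arrive at
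\[
  -\int\phi\,\dot Ah\le C_0K\int\phi\,A_1h
  +\frac C\kappa\E(\iota-K)_++CK^{-1/32}\E\iota .
\]
The supremum over $\phi$ gives the proposition.
\end{proof}

We shall also use that $\sigma$ removes little entropy from a smooth
function.

\begin{lemma}\label{lem:drop}
If $g$ is a smooth positive probability density on $\T$, then
\[
  \Ent g-\E\Ent(g*\sigma)\le I(g).
\]
\end{lemma}

\begin{proof}
Condition on $R$, and put $q(\xi):=\sum_jR_j^2|\xi^{(j)}|^2$. The signs of
the coordinates of $Y$ are independent, so \eqref{eq:round} gives
$\E e^{\scp Y\xi}\le e^{q(\xi)/2}$. Let $Z$ have density $g$, and let
$g^\theta$ be the density of $X:=Z+\theta Y$. Then
$J(\theta):=\Ent g-\Ent g^\theta$ is the relative entropy of the law of
$(X,Y)$ with respect to the product of its marginals. With
$\xi:=-\nabla\log g^\theta$, we have $J'(\theta)=\E\scp Y{\xi(X)}$. The
variational inequality for relative entropy, applied to
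$\scp Y{\xi(X)}-q(\xi(X))/2$, yields
\[
  J'\le J+\frac12\E q(\xi(X))\le J+\frac12\int\frac{q(\nabla g)}g .
\]
As $J(0)=0$, we get $J(1)\le\int q(\nabla g)/g$. Now average over $R$,
using $\E R_j^2=1$.
\end{proof}

\section{Summation over the scales}\label{sec:scales}

We now prove Theorem 2$'$. Normalize $\int f=1$, and put
\[
  F(t,s):=A_tf_s,\qquad H:=\Ent f .
\]
The variable $x\in\T$ is suppressed, and integrals without a differential
are taken over $\T$. We begin with the derivative in $s$.

\begin{lemma}\label{lem:vert}
For all $s,t>0$,
\[
  \int\frac{(s\partial_sF)^2}F\le C\,\frac st\,s^2I(f_{s/\sqrt2}).
\]
\end{lemma}

\begin{proof}
Let $g:=f_{s/\sqrt2}$, and let $\rho$ be the law of $tY$ convolved with
$\gamma_{s/\sqrt2}$. Then $F=\rho*g$ and
$s\partial_sF=s^2\Delta F=s^2\sum_i\partial_i\rho*\partial_ig$. By the
Cauchy--Schwarz inequality,
\[
  \int\frac{(\Delta F)^2}F
  \le\int_\T\int_{\R^n}\frac{\scp{\nabla\rho(y)}{\nabla g(z)}^2}{\rho(y)g(z)}
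  \dd y\dd z
  =\sum_i\int_{\R^n}\frac{(\partial_i\rho)^2}\rho\int_\T\frac{(\partial_ig)^2}g .
\]
The mixed terms vanish because $\rho$ is unconditional. It remains to show
that $\int_{\R^n}(\partial_i\rho)^2/\rho\le C/(st)$.

On the line, $k:=\chi_{[-a,a]}*\gamma_1$ satisfies $\int_\R k'^2/k\le C$
for all $a>0$. For $a\le1$ this follows from convexity. For $a\ge1$ and
$x\ge0$, we use $|k'(x)|\le\gamma_1(x-a)$ and
$k(x)\ge c\gamma_1(x-a)/(1+|x-a|)$. Now let $2L$ be the length of the chord
of $B$ through $Y$ parallel to $e_i$. Conditioning on the other
coordinates, and using convexity and scaling, we get
\[
  \int_{\R^n}\frac{(\partial_i\rho)^2}\rho\le\frac C{st}\,b,\qquad
  b:=\E\frac1{2L}.
\]
The number $b$ is the density of $Y_i$ at $0$. This density is even and
log-concave, hence at most $b\,2^{-b|x|}$ for $|x|\ge1/b$. So
$\E Y_i^2\le C/b^2$, and \eqref{eq:cov} gives $b\le C$.
\end{proof}

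For the derivative in $t$, let $(Z_s)_{s\ge0}$ be a process with
independent Gaussian increments, independent of $Y$, such that $Z_s$ has
density $f_s$. For $s<s'$ put
$\iota(s,s'):=\log f_s(Z_s)-\log f_{s'}(Z_{s'})$. Then
$\E e^{-\iota(s,s')}=1$, so \eqref{eq:elem} gives
\begin{equation}\label{eq:info}
  \E\big(\iota(s,s')-1\big)_+\le\E\iota(s,s')=\Ent f_s-\Ent f_{s'} .
\end{equation}
Define
\[
  \Gamma_\eps(t):=\big({-t\partial_tF}-4C_0\eps^{-1/8}F\big)_+\big|_{s=\eps t}.
\]
The point of the next lemma is the truncation at $\eps^{-4}$. It keeps
different values of $\eps$ from using the same entropy too often.

\begin{lemma}\label{lem:hor}
Let $0<\eps\le2^{-256}$ and $\cD:=\Ent f_{\eps t/2}-\Ent f_{t/\eps}$. Then
\[
  \int\Gamma_\eps(t)\le\frac C{\kappa_\eps}\,
  \E\Big(\min\{\iota(\eps t,t/\eps),\eps^{-4}\}-\eps^{-1/8}\Big)_+
  +C\eps^{1/256}\cD,
\]
where $\kappa_\eps=\log(1/\eps)$ in case (i), and $\kappa_\eps=1$ in case
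(ii).
\end{lemma}

\begin{proof}
Rescaling the torus, we may take $t=1$. Write $g:=f_{1/\eps}$, $Z:=Z_\eps$,
$Z':=Z_{1/\eps}=Z+G$ and $\iota:=\iota(\eps,1/\eps)$. By \eqref{eq:bruijn},
\begin{equation}\label{eq:fish}
  I(f_\eps)\le3\eps^{-2}\cD,\qquad I(g)\le3\eps^2\cD .
\end{equation}
Put
\[
  v(z):=\E\log g(z+G),\qquad h:=\min\{f_\eps,\exp(\eps^{-4}+v)\}.
\]
On the set $\Omega:=\{h<f_\eps\}$ we have $\E[\iota\mid Z]>\eps^{-4}$. So
\eqref{eq:info} and Jensen's inequality give
\begin{equation}\label{eq:omega}
  \int(f_\eps-h)\le\int_\Omega f_\eps\le2\eps^4\cD .
\end{equation}
Also, $\int f_\eps|\nabla v|^2\le I(g)$. Using \eqref{eq:cov}, and then the
Cauchy--Schwarz inequality with \eqref{eq:fish} and \eqref{eq:omega}, we
obtain
\[
  \int|\dot A(f_\eps-h)|\le\int|\nabla(f_\eps-h)|
  \le\int_\Omega f_\eps\big(|\nabla\log f_\eps|+|\nabla v|\big)\le C\eps\cD .
\]
We apply Proposition \ref{prop:sum} to $h$, with $K=4\eps^{-1/8}$. As
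$A_1h\le A_1f_\eps$, this leads to
\begin{equation}\label{eq:mid}
  \int\Gamma_\eps(1)\le\frac C{\kappa_\eps}\E_h(\iota_h-4\eps^{-1/8})_+
  +C\eps^{1/256}\E_h\iota_h+C\eps\cD .
\end{equation}

It remains to compare $\iota_h$ with $\iota$. The quantities
\[
  \cD_1:=\Ent f_\eps-\E\Ent(f_\eps*\sigma),\qquad
  \cD_2:=\E\big[\Ent(f_\eps*\sigma)-\Ent(g*\sigma)\big]
\]
are nonnegative, and $\cD_1+\cD_2\le\cD+I(g)\le C\cD$ by Lemma
\ref{lem:drop}. The minimizing property of the mean, \eqref{eq:beta} and
\eqref{eq:omega} show that
\begin{align*}
  \E_h\iota_h&=\E\int\beta\big(h(x-Y),h*\sigma(x)\big)\dd x\\
  &\le\E\int\beta\big(h(x-Y),f_\eps*\sigma(x)\big)\dd x
  \le2\cD_1+4\eps^4\cD\le C\cD .
\end{align*}
Next, the definition of $h$ gives
$\iota_h\le\min\{\iota,\eps^{-4}\}+\xi_1+\xi_2+\xi_3$, where
\[
  \xi_1:=|v(Z)-\log g(Z')|,\quad
  \xi_2:=\log\frac{g(Z')}{g*\sigma(Z'+Y)},\quad
  \xi_3:=\log\frac{g*\sigma(Z'+Y)}{h*\sigma(Z+Y)} .
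\]
The Gaussian Poincar\'e inequality gives
$\E\xi_1^2\le\eps^{-2}I(g)\le3\cD$. Since $\E e^{-\xi_2}=1$, Lemma
\ref{lem:drop} and \eqref{eq:elem} give
$\E(\xi_2-1)_+\le\E\xi_2\le I(g)\le3\eps^2\cD$. Finally, by
\eqref{eq:beta},
\[
  \E_h(e^{\xi_3}-1-\xi_3)
  =\E\int\beta\big(h*\sigma(x),g*\sigma(x+G)\big)\dd x
  \le2\cD_2+4\eps^4\cD\le C\cD .
\]
We have $\E_h\le\E$ on nonnegative variables, because $h\le f_\eps$. So
\eqref{eq:elem} yields $\E_h(\xi_i-\eps^{-1/8})_+\le C\eps^{1/8}\cD$ for
$i=1,2,3$. Inserting these bounds into \eqref{eq:mid} finishes the proof.
\end{proof}

We use this lemma only along the sparse sequence
\[
  \eps_k:=2^{-L_k},\qquad L_k:=2^{k+8},\qquad k\ge0,
\]
which satisfies $\eps_{k+1}=\eps_k^2$.

\begin{lemma}\label{lem:all}
We have
\[
  \sum_{k\ge0}\int_0^\infty\Big(\int\Gamma_{\eps_k}(t)\Big)\frac{\dd t}t
  \le C\Lambda H .
\]
\end{lemma}

\begin{proof}
By de Bruijn's identity, the integral of $\cD$ against $\dd t/t$ is at most
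$H\log(2/\eps^2)$. The error terms of Lemma \ref{lem:hor} therefore add up
to at most $CH$. For the main terms, put
\[
  \Phi_k(x):=\min\{x,\eps_k^{-4}\}\ \text{ if }x\ge\eps_k^{-1/16},\qquad
  \Phi_k(x):=0\ \text{ otherwise}.
\]
The variable $\iota(\eps_kt,t/\eps_k)$ is the sum of the $2L_k$ variables
$\iota(2^it,2^{i+1}t)$ with $-L_k\le i<L_k$. Since
$2L_k\eps_k^{-1/16}\le\eps_k^{-1/8}$, we have
\[
  \Big(\min\{\iota(\eps_kt,t/\eps_k),\eps_k^{-4}\}-\eps_k^{-1/8}\Big)_+
  \le\sum_{i=-L_k}^{L_k-1}\Phi_k\big(\iota(2^it,2^{i+1}t)\big).
\]
Thus the main terms contribute at most
\begin{equation}\label{eq:main}
  C\int_0^\infty\E\sum_k\frac{L_k}{\kappa_{\eps_k}}\,
  \Phi_k\big(\iota(s,2s)\big)\frac{\dd s}s .
\end{equation}
In each nonzero term, $L_k/\kappa_{\eps_k}\le C\Lambda$. This is clear in
case (i). In case (ii) it follows from
$2^{L_k/16}\le\iota(s,2s)\le\log(\sup f/\inf f)$. Moreover,
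$\eps_k^{-4}=\eps_{k+6}^{-1/16}$. So in $\sum_k\Phi_k(x)$, the last six
nonzero terms are at most $x$ each, and the earlier ones add up to at most
$2x$. Hence $\sum_k\Phi_k(x)\le16(x-1)_+$. By \eqref{eq:info}, the
expression \eqref{eq:main} is at most
\[
  C\Lambda\int_0^\infty(\Ent f_s-\Ent f_{2s})\frac{\dd s}s\le C\Lambda H .
  \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem 2$'$]
Put
\[
  u(\tau,\eps):=F(e^\tau,\eps e^\tau),\qquad
  P(\tau,\eps):=\eps^{-1/4}\frac{(\eps\partial_\eps u)^2}u .
\]
We have $\eps\partial_\eps u=s\partial_sF$ and
$\partial_\tau u=t\partial_tF+s\partial_sF$. Therefore
\begin{align}
  |\eps\partial_\eps u|&\le\eps^{1/4}u+P,\label{eq:ode1}\\
  -\partial_\tau u&\le C\eps^{-1/8}u+P+\Gamma_\eps(e^\tau)\label{eq:ode2}
\end{align}
for $\eps\le1$. Lemma \ref{lem:vert} and \eqref{eq:bruijn} show that
$P_\eps:=\int_\R P(\tau,\eps)\dd\tau$ satisfies
$\int P_\eps\le C\eps^{3/4}H$. Together with Lemma \ref{lem:all}, this
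implies that the functions
\[
  W_k:=P_{\eps_{k+1}}+\int_0^\infty\Gamma_{\eps_{k+1}}(t)\frac{\dd t}t
  +\eps_k^{-1/2}\int_0^{\eps_k}P_\eps\frac{\dd\eps}\eps
\]
satisfy $\sum_k\int W_k\le C\Lambda H$.

Fix $x\in\T$ and $\tau\in\R$, and let
\[
  U_k:=\int_0^1u(\tau+\theta\eps_k^{1/2},\eps_k)\dd\theta .
\]
For each $\theta$, we move from
$(\tau+\theta\eps_{k+1}^{1/2},\eps_{k+1})$ to
$(\tau+\theta\eps_k^{1/2},\eps_{k+1})$, and from there to
$(\tau+\theta\eps_k^{1/2},\eps_k)$. We apply Gronwall's inequality, with
\eqref{eq:ode2} on the first segment and \eqref{eq:ode1} on the second.
Since $\eps_{k+1}^{-1/8}\eps_k^{1/2}=\eps_k^{1/4}$, averaging over $\theta$
gives
\[
  U_{k+1}\le\exp(C\eps_k^{1/4})\,(U_k+W_k).
\]
As $f$ is bounded and the kernels converge in $L^1(\R^n)$, we have
$U_k\to A_{e^\tau}f(x)$. Hence
\begin{equation}\label{eq:chain}
  A_{e^\tau}f\le C\Big(U_0+\sum_kW_k\Big).
\end{equation}

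To bound $U_0$, we use $F\le2f_s+2(\sqrt F-\sqrt{f_s})^2$. Since $\eps_0$
is an absolute constant, this gives
\[
  U_0\le C\cH f+CW',\qquad
  W':=\int_0^\infty\Big(\sqrt{F(t,\eps_0t)}-\sqrt{f_{\eps_0t}}\Big)^2
  \frac{\dd t}t .
\]
By convexity and \eqref{eq:cov},
\[
  \int\big(\sqrt{F(t,s)}-\sqrt{f_s}\big)^2
  \le\E\int\big(\sqrt{f_s(x+tY)}-\sqrt{f_s(x)}\big)^2\dd x
  \le\frac{t^2}4I(f_s),
\]
so $\int W'\le CH$ by \eqref{eq:bruijn}. Neither $W'$ nor the $W_k$ depend
on $\tau$. Taking the supremum over $\tau$ in \eqref{eq:chain}, we obtain
Theorem 2$'$ with $W=C(W'+\sum_kW_k)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ald} J.~M. Aldaz.
The weak type $(1,1)$ bounds for the maximal function associated to cubes
grow to infinity with the dimension.
\emph{Annals of Mathematics}, 173:1013--1023, 2011.

\bibitem{bou1} J.~Bourgain.
On high dimensional maximal functions associated to convex bodies.
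\emph{American Journal of Mathematics}, 108:1467--1476, 1986.

\bibitem{bou2} J.~Bourgain.
On the $L^p$-bounds for maximal functions associated to convex bodies in
$\R^n$. \emph{Israel Journal of Mathematics}, 54:257--265, 1986.

\bibitem{bou3} J.~Bourgain.
On the Hardy--Littlewood maximal function for the cube.
\emph{Israel Journal of Mathematics}, 203:275--293, 2014.

\bibitem{car} A.~Carbery.
An almost-orthogonality principle with applications to maximal functions
associated to convex bodies.
\emph{Bulletin of the American Mathematical Society}, 14:269--273, 1986.

\bibitem{ds} N.~Dunford and J.~T. Schwartz.
\emph{Linear Operators, Part I}. Interscience, 1958.

\bibitem{kla} B.~Klartag.
A Berry--Esseen type inequality for convex bodies with an unconditional
basis. \emph{Probability Theory and Related Fields}, 145:1--33, 2009.

\bibitem{mnsw} M.~Mirek, J.~Niksi\'nski, T.~Z. Szarek, and B.~Wr\'obel.
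Dimension-free bounds for Hardy--Littlewood maximal functions over
unconditional convex bodies, 2026. arXiv:2612.25621.

\bibitem{msw} M.~Mirek, T.~Z. Szarek, and B.~Wr\'obel.
Dimension-free estimates for discrete maximal functions over cubes in
$\mathbb Z^d$, 2026. arXiv:2609.24030.

\bibitem{mue} D.~M\"uller.
A geometric bound for maximal functions associated to convex bodies.
\emph{Pacific Journal of Mathematics}, 142:297--312, 1990.

\bibitem{som} F.~Sommer.
Dimension free $L^p$-bounds of maximal functions associated to products of
Euclidean balls, 2017. arXiv:1703.07728.

\bibitem{ste} E.~M. Stein.
The development of square functions in the work of A.~Zygmund.
\emph{Bulletin of the American Mathematical Society}, 7:359--376, 1982.

\bibitem{ss} E.~M. Stein and J.-O. Str\"omberg.
Behavior of maximal functions in $\R^n$ for large $n$.
\emph{Arkiv f\"or Matematik}, 21:259--269, 1983.

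\bibitem{wan} Z.~Wang.
The Lebesgue differentiation theorem under renorming in infinite
dimensions, 2026. arXiv:2612.20851.

\end{thebibliography}
\end{document}
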